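# The Milnor–Wood inequality in arbitrary rank and maximal representations of non-uniform complex hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every maximal representation of a lattice in SU(n,1), n ≥ 2, into a Hermitian Lie group comes from a totally geodesic holomorphic or antiholomorphic embedding of the ball. For general targets this was known only for uniform lattices. We also prove the Milnor–Wood inequality on varieties of general type, with its equality case, for all Hermitian targets. This was known only for classical targets of rank at most two.

## 1. Introduction

Let $D$ be an irreducible Hermitian symmetric space of noncompact type and rank $r$, and let $G=\mathrm{Aut}^\circ(D)$. Normalise the Kähler form $\omega_D$ to have minimal holomorphic sectional curvature $-1$. Throughout, $n\ge2$. Results for semisimple Hermitian groups follow by projecting to the simple adjoint factors, since the rank and the Toledo invariant are additive.

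A **standard ball** in $D$ is a $G$-translate of the totally geodesic complex ball $\mathbb B^n\subset D$ given by one of the following inclusions.

* (a) $\mathfrak{su}(n,1)\subset\mathfrak{su}(p,q)$ with $p\ge nq$, acting on $(\mathbb C^{n,1}\otimes\mathbb C^q)\oplus\mathbb C^{p-nq}$.
* (b) $n=2$ and $\mathfrak{su}(2,1)\subset\mathfrak{su}(4,2)\subset\mathfrak e_{6(-14)}$, where the first inclusion is (a).

On a standard ball, $\omega_D$ restricts to $r\,\omega_{\mathbb B^n}$.

### Previous results

**Lattices.** For a lattice $\Gamma\subset\mathrm{SU}(n,1)$ and $\rho:\Gamma\to G$, Burger and Iozzi [BI] defined a Toledo invariant $i_\rho$ and proved $|i_\rho|\le r$. The representation is *maximal* if $|i_\rho|=r$. It is conjectured that all maximal representations come from totally geodesic embeddings of the ball (see [Po], [KM17]). This was proved in the following cases.

* Targets of rank one: Corlette [Co], Burger–Iozzi [BI], Koziarz–Maubon [KM08].
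* Arbitrary lattices and Zariski dense representations into $\mathrm{SU}(p,q)$ with $p\ne q$: Pozzetti [Po]. Her structure theorem for general representations leaves a possible factor of tube type.
* Uniform lattices: Koziarz–Maubon [KM17] for classical targets, and Chaput–Maubon [CM] for exceptional targets.

**Varieties of general type.** Koziarz and Maubon [KM10] defined a Toledo invariant on smooth varieties of general type. They proved the Milnor–Wood inequality and its equality case for classical targets of rank at most two other than $\mathrm{SO}^*(10)$. Costantini and Greb [CG] extended this to klt varieties and remarked that the rank restriction should be unnecessary.

In arbitrary rank there are results when the equivariant map is assumed holomorphic. These include the Arakelov inequality of Viehweg and Zuo [VZ] and its log canonical extension [A]; see also [Sp].

### New results

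**Theorem 1.** *Let $\Gamma\subset \mathrm{SU}(n,1)$ be any lattice and let $\rho:\Gamma\to G$ be maximal. Then there is a $\rho$-equivariant holomorphic or antiholomorphic isomorphism from $\mathbb B^n$ onto a standard ball. Consequently $\rho(g)=\varphi(g)\chi(g)$, where $\varphi:\mathrm{SU}(n,1)\to G$ is a homomorphism and $\chi$ is a homomorphism from $\Gamma$ to a compact subgroup centralising the image of $\varphi$.*

In particular, no such lattice has a maximal representation into a group of tube type.

For the next results, let $Y$ be a normal projective variety of dimension $n$ with log canonical singularities and $K_Y$ ample. Let $U\subset Y_{\rm reg}$ be Zariski open with $\operatorname{codim}(Y\setminus U)\ge2$. For $\rho:\pi_1(U)\to G$ put
$$\tau(\rho)=\frac1{4\pi m^{n-1}}\int_C f^*\omega_D .$$
Here $f:\widetilde U\to D$ is any smooth equivariant map, and $C\subset U$ is the intersection of $n-1$ general members of a very ample system $|mK_Y|$. The class $[C]/m^{n-1}\in H_2(U,\mathbb Q)$ does not depend on these choices. This is the invariant used in [KM10] and [CG].

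We also need a constant $\kappa$, equal to $\dim D$ divided by the index of the compact dual of $D$.

| Lie algebra | $\mathfrak{su}(p,q)$, $p\ge q$ | $\mathfrak{sp}(2\ell,\mathbb R)$ | $\mathfrak{so}^*(2\ell)$, $\ell\ge4$ | $\mathfrak{so}(\ell,2)$, $\ell\ge3$ | $\mathfrak e_{6(-14)}$ | $\mathfrak e_{7(-25)}$ |
|---|---|---|---|---|---|---|
| $r$ | $q$ | $\ell$ | $\lfloor \ell/2\rfloor$ | $2$ | $2$ | $3$ |
| $\kappa$ | $pq/(p+q)$ | $\ell/2$ | $\ell/4$ | $1$ | $4/3$ | $3/2$ |

Put $\kappa'=7/4$ for $\mathfrak e_{7(-25)}$, and $\kappa'=\kappa$ otherwise.

**Theorem 2.** *Every representation $\rho:\pi_1(U)\to G$ satisfies*
$$|\tau(\rho)|\le r\,\frac{K_Y^n}{n+1}\tag{1}$$
*and*
$$|\tau(\rho)|\le \kappa'\,\frac{K_Y^n}{n}.\tag{2}$$
*Equality holds in (1) if and only if there is a $\rho$-equivariant holomorphic or antiholomorphic local diffeomorphism from $\widetilde U$ to a standard ball. In that case $\rho$ is reductive, and this map is the only $\rho$-equivariant pluriharmonic map $\widetilde U\to D$.*

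Except for $\mathfrak e_{7(-25)}$, inequality (2) is sharp: it is an equality for the uniformising representation of a compact quotient of $D$. We do not claim that $7/4$ is optimal.

**Theorem 3.** *Let $X$ be a smooth projective $n$-fold of general type with canonical model $Y$. Every $\rho:\pi_1(X)\to G$ satisfies (1). Equality holds if and only if $Y$ is smooth and its universal cover maps equivariantly, by a holomorphic or antiholomorphic isomorphism, onto a standard ball.*

*More generally, if $Y$ in Theorem 2 is klt and equality holds in (1), then $Y$ is the quotient of a smooth compact ball quotient by a finite group acting freely in codimension one.*

### Method

Our method has a parallel in the work of He and Liu [HL] on rank two Higgs bundles. For a trace-free Higgs field $\theta$ of rank two, they show that $\theta\wedge\theta=0$ makes the scalar $\theta^2$ a symmetric differential of rank at most one. When this differential is nonzero, it controls the whole Higgs bundle: $\theta$ factors through a saturated line subsheaf of $\Omega^1$, and the bundle is a module on a double cover. They also obtain a Milnor–Wood inequality for $\mathrm{SU}(1,1)$ by bounding the degree of a saturated line subsheaf of $\Omega^1$.

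We use the square of the Higgs field in higher rank. Suppose $\theta$ interchanges the summands of $E=W\oplus V$. The operators $\theta_u\theta_v$ are no longer scalars, but integrability makes them endomorphisms of the Kronecker module $T\otimes W\to V$. This forces the Harder–Narasimhan filtration of that module to be invariant under the other half of $\theta$. Each graded piece is then bounded by a slope estimate of the kind used in [VZ].

## 2. Preliminaries

Write the complexified Lie algebra of $G$ as $\mathfrak g=\mathfrak p^-\oplus\mathfrak k\oplus\mathfrak p^+$, and let $K$ be the complexified isotropy group. Let $z$ be the central element of $\mathfrak k$ that acts by $\pm1$ on $\mathfrak p^\pm$. Normalise the invariant form so that long roots have square length $2$. Then $\langle z,z\rangle=\kappa$, and $\omega_D/4\pi$ is the Chern form of the rational character $-\langle z,\cdot\rangle$ of $K$ (see [KM10, §2]).

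In cases (a) and (b), write $\mathfrak s=\mathfrak s^-\oplus\mathfrak s^0\oplus\mathfrak s^+\subset\mathfrak g$ for the complexification of $\mathfrak{su}(n,1)$, and $z_{\mathfrak s}$ for its grading element.

The conjugation of $\mathfrak g$ fixing a Chevalley basis induces an antiholomorphic isometry of $D$. This isometry normalises $G$, permutes the standard balls and changes the sign of $\tau$. It therefore suffices to bound $\tau$ from above and to treat equality when $\tau>0$.

We use the following known results.

**(F1)** If $\rho$ is reductive, there is a $\rho$-equivariant pluriharmonic map $f:\widetilde U\to D$ (Mochizuki [Moc, Proposition A.18]). It gives a holomorphic $K$-bundle $P$ on $U$ and a holomorphic Higgs field $\theta=\beta+\gamma$. Here $\beta$ and $\gamma$ are one-forms with values in $P(\mathfrak p^+)$ and $P(\mathfrak p^-)$. Tangent vectors $u,v$ satisfy $[\theta_u,\theta_v]=0$, that is,
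$$[\beta_u,\gamma_v]=[\beta_v,\gamma_u].\tag{3}$$
The map $f$ is holomorphic exactly when $\gamma=0$, and then $\beta=df$.

**(F2)** On a compact curve, a harmonic bundle has degree zero, and its Higgs-invariant subbundles have degree at most zero. An invariant subbundle of degree zero is flat, and its orthogonal complement is holomorphic. This follows from the Chern–Weil formula [Si, §3].

**(F3)** The tangent sheaf of $Y$ is semistable with respect to $K_Y$ (Guenancia [Gu, Theorem A]). By Flenner's restriction theorem [Fl], the bundle $\Omega:=\Omega^1_U|_C$ is therefore semistable when $m$ is large and $C$ is general. By the Lefschetz theorem for quasi-projective varieties, $\pi_1(C)\to\pi_1(U)$ is surjective. We call such curves *good*.

**(F4)** Tensor products of semistable bundles on a complex projective curve are semistable.

Note also that every smooth plurisubharmonic function on $U$ is constant, because any two points of $U$ lie on a connected complete curve in $U$.

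Sections 3–5 prove the following statement.

**Proposition 4.** *Let $\rho$ be reductive and let $C$ be good. Put $\tau_C=m^{n-1}\tau(\rho)$ and $\mu=\mu(\Omega)=m^{n-1}K_Y^n/n$. Then*
$$\tau_C\le\kappa'\mu\qquad\text{and}\qquad\tau_C\le\frac{rn}{n+1}\,\mu .$$
*If the second inequality is an equality, then $G$ and $n$ are as in (a) or (b), and the following holds.*

**(M)** *At every point of $C$, the form $\gamma$ vanishes and $\beta:T_U\to P(\mathfrak p^+)$ is injective. Moreover, there is a $\theta$-invariant subbundle $\mathcal A\subset P(\mathfrak k)|_C$ of degree zero whose centraliser in $\mathfrak p^+\oplus\mathfrak p^-$ is, at every point, $K$-conjugate to $\mathfrak s^+\oplus\mathfrak s^-$.*

Although we work over $C$, we keep all $n$ components of $\theta$. We write $T=\Omega^*=T_U|_C$.

## 3. The Kronecker inequality

**Proposition 5.** *Let $\Omega=T^*$ be a semistable bundle of rank $n\ge2$ and slope $\mu>0$ on a smooth projective curve $C$. Let $E=W\oplus V$ have degree zero, where $W$ and $V$ have arbitrary positive ranks $q$ and $p$. Let $\theta:T\otimes E\to E$ interchange $W$ and $V$ and satisfy $\theta_u\theta_v=\theta_v\theta_u$. Assume that every $\theta$-invariant subbundle has degree at most zero. Then*
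$$\deg W\le\frac{p'q}{p'+q}\,\mu,\qquad p'=\min(p,nq).$$
*If $\deg W=nq\mu/(n+1)$, then $\theta$ maps $T\otimes W$ isomorphically onto a subbundle $V_1\subset V$, we have $\deg(W\oplus V_1)=0$, and $\theta$ vanishes on $V$.*

*Proof.* **Step 1: a filtration.** Work over the field $F=\mathbb C(C)$. A Kronecker module is a pair $(W',V')$ of finite-dimensional $F$-vector spaces with a linear map $T_F\otimes W'\to V'$. These form an abelian category. Give a nonzero module the slope
$$\nu=\frac{\dim W'}{\dim W'+\dim V'}\in[0,1].$$
The module $T_F\otimes W_F\to V_F$ has a Harder–Narasimhan filtration with slopes $\nu_1>\dots>\nu_k\ge0$. Taking saturations gives subbundles
$$0=E_0\subset E_1\subset\dots\subset E_k=E,\qquad E_j=W_j\oplus V_j .$$

**Step 2: each $E_j$ is $\theta$-invariant.** We may assume $0<j<k$. By construction $\theta(T\otimes W_j)\subset V_j$. All Harder–Narasimhan slopes of the Kronecker module $E_j$ are positive, so it has no nonzero quotient of slope zero. Hence, over $F$,
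$$V_j=\sum_{v\in T_F}\theta_vW_j .$$
For $u,v\in T_F$, the operator $\theta_u\theta_v$ preserves $W$ and $V$ and commutes with every $\theta_w$. It is thus an endomorphism of the Kronecker module, so it preserves the Harder–Narasimhan filtration. Therefore
$$\theta_uV_j=\sum_v\theta_u\theta_vW_j\subset W_j .$$
Since $W_j$ is saturated, this inclusion holds on all of $C$. In particular $\deg E_j\le0$.

**Step 3: the graded pieces.** Put $W^j=W_j/W_{j-1}$ and $V^j=V_j/V_{j-1}$, of ranks $q_j$ and $p_j$. We claim that, when both ranks are positive,
$$\mu(W^j)-\mu(V^j)\le\mu .\tag{4}$$
For a vector bundle $A$, let $A^{\ge t}$ be the part of its usual Harder–Narasimhan filtration with slopes at least $t$. By (F4), $\theta$ maps $T\otimes(W^j)^{\ge t}$ into $(V^j)^{\ge t-\mu}$. These two subbundles therefore form a submodule of the semistable Kronecker module $(W^j,V^j)$. It follows that
$$\frac{\operatorname{rk}(W^j)^{\ge t}}{q_j}\le\frac{\operatorname{rk}(V^j)^{\ge t-\mu}}{p_j}.$$
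For $t_0\ll0$ we have $\mu(A)=t_0+\int_{t_0}^\infty(\operatorname{rk}A^{\ge t}/\operatorname{rk}A)\,dt$. Integrating the inequality in $t$ gives (4).

**Step 4: summation.** Put $d_j=\deg(E_j/E_{j-1})$ and $\phi(a,b)=ab/(a+b)$. When $p_jq_j\ne0$,
$$\deg W^j=\nu_jd_j+\phi(p_j,q_j)\bigl(\mu(W^j)-\mu(V^j)\bigr).$$
When $p_jq_j=0$, we have $\deg W^j=\nu_jd_j$. Summation by parts, using $\deg E=0$, gives
$$\deg W\le\sum_{j<k}(\nu_j-\nu_{j+1})\deg E_j+\mu\sum_j\phi(p_j,q_j).\tag{5}$$
The first sum is at most zero by Step 2.

If $q_j>0$, semistability forces $T\otimes W^j\to V^j$ to be generically surjective, so $p_j\le nq_j$. The function $\phi$ is increasing, concave and homogeneous of degree one, hence superadditive. Summing over the indices with $q_j>0$ gives $\sum\phi(p_j,q_j)\le\phi(p',q)$. This proves the inequality.

**Step 5: equality.** We have $\phi(p_j,q_j)\le nq_j/(n+1)$, with equality only if $q_j=0$ or $p_j=nq_j$. So if $\deg W=nq\mu/(n+1)$, the only possible slopes $\nu_j$ are $1/(n+1)$ and $0$. Thus $W_1=W$ and $\operatorname{rk}V_1=nq$, and (5) forces $\deg E_1=0$.

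The map $T\otimes W\to V_1$ is generically an isomorphism, and
$$\deg(T\otimes W)=n\deg W-nq\mu=-\deg W=\deg V_1 .$$
It is therefore an isomorphism everywhere.

For $x\in V$, the relation $\theta_u\theta_vx=\theta_v\theta_ux$ now gives $u\otimes\theta_vx=v\otimes\theta_ux$ in $T\otimes W$. Taking $u,v$ linearly independent shows that $\theta x=0$. ∎

## 4. Proposition 4 for all groups except $E_{6(-14)}$

Replace $C$ by a finite étale cover on which $\rho$ lifts to the real form of the simply connected complex group. This is possible because the obstruction lies in $H^2$ of a surface group with finite coefficients. The cover preserves semistability and multiplies all degrees by the same number.

Let $R$ be an irreducible representation of $\mathfrak g$. The eigenvalues of $z$ on $R$ differ by integers. Grouping them by parity gives $R=R_W\oplus R_V$, and $\mathfrak p^\pm$ interchange the two summands. Label the summands so that $t=-\operatorname{tr}(z|R_W)\ge0$, and let their dimensions be $b$ and $a$ respectively.

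The determinant of $R_W$ is the character $-(t/\kappa)\langle z,\cdot\rangle$. So the associated bundle $W$ has degree $t\tau_C/\kappa$. By (F1), (F2) and Proposition 5,
$$\frac t\kappa\,\tau_C\le\frac{ab}{a+b}\,\mu .\tag{6}$$

Each classical algebra has a representation on which $z$ has exactly two eigenvalues: a spin representation for $\mathfrak{so}(\ell,2)$, and the standard representation otherwise. The eigenvalues differ by one and $z$ has trace zero, so $t=ab/(a+b)$. Then (6) gives $\tau_C\le\kappa\mu$.

For $\mathfrak e_7$, take the $56$-dimensional representation. The eigenvalues $\frac32,\frac12,-\frac12,-\frac32$ have multiplicities $1,27,27,1$. Thus $a=b=28$ and $t=12$, and (6) gives $\tau_C\le\frac74\mu$.

For the entries of the table other than $\mathfrak{su}(p,q)$ and $\mathfrak e_{6(-14)}$,
$$\kappa'\le\frac{5r}8<\frac{2r}3\le\frac{rn}{n+1}.$$
So the second inequality of Proposition 4 is strict for these groups.

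For $\mathfrak{su}(p,q)$, the standard representation gives $\mathfrak p^+=\mathrm{Hom}(R_W,R_V)$, $\operatorname{rk}W=q=r$ and $\deg W=\tau_C$. Proposition 5 gives $\tau_C\le qn\mu/(n+1)$.

Suppose equality holds. Then $p\ge nq$, $\gamma=0$, and $\beta$ identifies $T\otimes W$ with $V_1$. By (F2), the orthogonal complement $V_2$ of $W\oplus V_1$ is holomorphic. Let $\mathrm{End}(W)$ act on
$$E=W\oplus(T\otimes W)\oplus V_2$$
by $A\mapsto(A,1\otimes A,0)$, and let $\mathcal A$ consist of the trace-free parts of these operators.

The bundle $\mathcal A$ has degree zero and commutes with $\theta$. Its centraliser in $\mathrm{Hom}(W,V)\oplus\mathrm{Hom}(V,W)$ is $(T\oplus T^*)\otimes\mathrm{id}_W$, which is a conjugate of $\mathfrak s^+\oplus\mathfrak s^-$. The construction is canonical, so $\mathcal A$ descends to the original curve. This proves (M). ∎

## 5. Proposition 4 for $E_{6(-14)}$

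Here we replace the Harder–Narasimhan filtration by Kempf's instability filtration, following the method of Ramanan and Ramanathan.

### 5.1 Optimal cocharacters

View rational cocharacters $h$ of $K$ as elements of $\mathfrak k$. Subscripts on $\mathfrak p^\pm$ and $\mathfrak k$ refer to eigenvalues of $h$. Call $h$ *admissible* for $\xi\in(\mathfrak p^+)^n$ if $\xi\in(\mathfrak p^+_{\ge1})^n$. Call it *optimal* if it has least norm among admissible cocharacters. The element $z$ is always admissible.

For $\xi\ne0$ we use two standard results ([Ke], [Ne, §9], [RR, §1]).

**(K1)** Optimal cocharacters exist. They all define the same parabolic subgroup $Q\subset K$, with Lie algebra $\mathfrak k_{\ge0}$, and they are conjugate under $Q$. If $\xi$ is defined over a field of characteristic zero, so are $Q$ and some optimal cocharacter.

**(K2)** Let $h$ be admissible, let $L\subset K$ be its centraliser, and let $\xi^0$ be the component of $\xi$ in $(\mathfrak p_1^+)^n$. Then $h$ is optimal if and only if there is a homogeneous polynomial on $(\mathfrak p_1^+)^n$, of some degree $N>0$, that is nonzero at $\xi^0$ and transforms under $L$ by the character $N\langle h,\cdot\rangle/\langle h,h\rangle$. In particular, if $h$ is optimal for $\xi$, it is optimal for $\xi^0$.

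**Lemma 6.** *Let $\beta:\mathbb C^n\to\mathfrak p^+$ and $\gamma:\mathbb C^n\to\mathfrak p^-$ be linear maps satisfying (3), with $\beta\ne0$. If $h$ is optimal for $\beta$, then $\gamma$ takes values in $\mathfrak p^-_{\ge-1}$.*

*Proof.* The statement is clear if $h=z$. By (K1), we may therefore assume $\langle h,h\rangle<\langle z,z\rangle=4/3$.

Suppose that the lowest nonzero component $\gamma'$ of $\gamma$ has eigenvalue $\lambda<-1$. The component of (3) with eigenvalue $1+\lambda$ is
$$[\beta^0_u,\gamma'_v]=[\beta^0_v,\gamma'_u].\tag{7}$$

Choose a Cartan subalgebra of $\mathfrak k$ containing $h$, and identify it with its dual. Let $\Psi$ be the set of roots of $\mathfrak p^+$, and put $\Psi_1=\{\delta\in\Psi:\delta(h)=1\}$. Distinct elements of $\Psi$ have inner product $0$ or $1$. No three are mutually orthogonal, because $r=2$.

Since $h$ is optimal for $\beta^0$, it minimises the norm subject to $\delta(h)\ge1$ for all $\delta\in\Psi_1$. Hence $h=\sum_{\delta\in\Psi_1}c_\delta\delta$ with $c_\delta\ge0$, and $\langle h,h\rangle=\sum c_\delta$. If $-\alpha$ is a root of $\mathfrak p^-_\lambda$, then $\alpha\in\Psi\setminus\Psi_1$, so
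$$1<\alpha(h)\le\langle h,h\rangle<4/3 .\tag{8}$$

Let $\mathfrak l$ be the sum of those simple factors of the centraliser of $h-z$ in $\mathfrak g$ on which $z$ acts nontrivially. Then $\mathfrak l\cap\mathfrak p^+=\mathfrak p_1^+$. The element $h$ lies in $\mathfrak l$ and is its grading element. The factors of $\mathfrak l$ are simply laced and of Hermitian type. Their real ranks add up to at most two, and their constants $\kappa$ add up to $\langle h,h\rangle$. By (8) and the table, $\mathfrak l$ has one of the types
$$\mathfrak{su}(1,1)\oplus\mathfrak{su}(b,1)\ \ (b\ge2),\qquad\mathfrak{su}(3,2),\qquad\mathfrak{so}^*(10).$$

*First type.* Here $\Psi_1=\{\delta_0\}\cup\{\delta_1,\dots,\delta_b\}$, with root vectors $e_i$, and
$$h=\frac{\delta_0}2+\frac{\delta_1+\dots+\delta_b}{b+1}.$$
Write $\beta_u^0=c(u)e_0+\beta'_u$ with $\beta'_u\in\mathbb C^b=\operatorname{span}(e_1,\dots,e_b)$. Optimality implies that $c\ne0$ and that $\beta'$ is surjective. Otherwise, after conjugating by $\mathrm{SL}_b$ inside $L$, the grading element of $\mathfrak{su}(b,1)$ or of $\mathfrak{su}(1,1)\oplus\mathfrak{su}(b-1,1)$ would be admissible and shorter.

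Every $\alpha$ as in (8) has $\langle\alpha,\delta_0\rangle=1$, since otherwise $\alpha(h)\le b/(b+1)$. So $\operatorname{ad}e_0$ is injective on $\mathfrak p^-_\lambda$. Moreover, $[e_0,\gamma'_v]$ and $[\beta'_u,\gamma'_v]$ have $\delta_0$-weights $1$ and $-1$ respectively.

The weight $1$ part of (7) gives $\gamma'_v=c(v)y$ for some $y\ne0$. The weight $-1$ part then gives $[\beta'_u,y]=0$ for all $u\in\ker c$. Thus $y$ commutes with a hyperplane of $\mathbb C^b$. After conjugating, we may take this hyperplane to be $\operatorname{span}(e_2,\dots,e_b)$.

Each root $-\alpha$ occurring in $y$ is then orthogonal to $\delta_2,\dots,\delta_b$. Hence $\alpha(h)\le\frac12+\frac1{b+1}\le1$, contradicting (8).

*Second and third types.* For $\mathfrak{su}(3,2)$, the set $\Psi_1$ has six elements and $h=\frac15\sum_{\delta\in\Psi_1}\delta$. For $\mathfrak{so}^*(10)$, it has ten elements, $h=\frac18\sum_{\delta\in\Psi_1}\delta$, and $4h$ lies in the root lattice. In both cases, $\alpha(h)>1$ forces $\langle\alpha,\delta\rangle=1$ for every $\delta\in\Psi_1$.

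So each $\delta-\alpha$ is a root. These roots are distinct for distinct pairs $(\delta,\alpha)$: if $\delta-\delta'=\alpha-\alpha'$, this vector is orthogonal to $\Psi_1$, hence to itself. Therefore the bracket $\mathfrak p_1^+\otimes\mathfrak p^-_\lambda\to\mathfrak k$ is injective, and (7) becomes
$$\beta_u^0\otimes\gamma'_v=\beta_v^0\otimes\gamma'_u .$$
Since $\gamma'\ne0$, all the $\beta_u^0$ are multiples of one vector of $\mathfrak p^+$.

That vector is $K$-conjugate to a sum of root vectors for at most two orthogonal roots. Half the sum of these roots is admissible for it and has square norm at most $1$. This contradicts the optimality of $h$ and (8). ∎

### 5.2 The inequality

The bundle $P|_C$ is trivial at the generic point of $C$. If $\beta\ne0$, apply (K1) over $\mathbb C(C)$. After changing the trivialisation, we may take the optimal cocharacter $h$ to be constant. Since $K/Q$ is projective, we obtain a reduction $P_Q$ over all of $C$ such that $\beta$ has values in $P_Q(\mathfrak p^+_{\ge1})$. If $\beta=0$, put $h=0$ and $Q=L=K$.

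Let $P_L$ be the associated Levi bundle. Define $d$ in the centre of $\operatorname{Lie}L$ by $\chi(d)=\deg P_L(\chi)$ for all characters $\chi$. Then $\tau_C=-\langle z,d\rangle$.

We first claim that
$$-\langle h,d\rangle\le\langle h,h\rangle\,\mu .\tag{9}$$
This is trivial if $h=0$. Otherwise take $N$ as in (K2), and let $I$ be the space of all degree $N$ polynomials on $(\mathfrak p^+_1)^n$ with character $\chi=N\langle h,\cdot\rangle/\langle h,h\rangle$. As a $\mathrm{GL}_n$-module, $I^*$ is a direct summand of a sum of copies of $(\mathbb C^n)^{\otimes N}$. Evaluation at $\beta^0$ therefore gives a nonzero section of $P_L(\chi)\otimes\Omega^{\otimes N}$. By (F4), $\chi(d)+N\mu\ge0$, which is (9).

Next, (K2) shows that $h$ is optimal for $\beta$ at a general point of $C$. By Lemma 6, $\gamma$ has values in $P_Q(\mathfrak p^-_{\ge-1})$; this is automatic if $h=0$. Hence both $\beta$ and $\gamma$ have nonnegative weights for $h-z$.

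Let $t_1>\dots>t_k$ be the eigenvalues of $h-z$ on $\mathfrak g$. Let $\mathcal G_i\subset P(\mathfrak g)$ be the subbundle with eigenvalues at least $t_i$. These subbundles are $\theta$-invariant, so (F2) gives
$$\operatorname{tr}\bigl(\operatorname{ad}(h-z)\operatorname{ad}d\bigr)=\sum_it_i\deg(\mathcal G_i/\mathcal G_{i-1})=\sum_{i<k}(t_i-t_{i+1})\deg\mathcal G_i\le0 .$$
Thus $\langle h-z,d\rangle\le0$. Combining this with (9),
$$\tau_C=-\langle h,d\rangle+\langle h-z,d\rangle\le\langle h,h\rangle\mu\le\frac43\mu\le\frac{2n}{n+1}\mu .$$
This proves both inequalities of Proposition 4. Equality throughout forces $n=2$ and $h=z$.

### 5.3 The equality case

Use the decomposition
$$\mathfrak e_6=\mathfrak{sl}_6\oplus\mathfrak{sl}_2\oplus(\Lambda^3\mathbb C^6\otimes\mathbb C^2),\qquad\mathbb C^6=\mathbb C^3\otimes\mathbb C^2 .$$
Here $\mathfrak s=\mathfrak{sl}_3$ acts on $\mathbb C^3$, and $z=z_{\mathfrak s}$. We have $\Lambda^3\mathbb C^6=S^3\mathbb C^2\oplus(\mathfrak s\otimes\mathbb C^2)$. Hence
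$$\mathfrak g=\mathfrak a\oplus(\mathfrak s\otimes M),\tag{10}$$
where $\mathfrak a$ is the centraliser of $\mathfrak s$, which is reductive of dimension $14$. Under $\mathfrak{sl}_2\oplus\mathfrak{sl}_2\subset\mathfrak a$, the multiplicity space is $M=\mathbb C\oplus S^2\mathbb C^2\oplus(\mathbb C^2\boxtimes\mathbb C^2)$.

Two facts follow from (10):

* the centraliser of $\mathfrak s^+$ in $\mathfrak k$ is $\mathfrak a$;
* the centraliser of $\mathfrak a$ in $\mathfrak p^+\oplus\mathfrak p^-$ is $\mathfrak s^+\oplus\mathfrak s^-$.

Let $O\subset(\mathfrak p^+)^2$ be the $K$-orbit of a basis of $\mathfrak s^+$. Its dimension is $46-14=32$, so it is open. Its stabiliser is reductive, so $O$ is affine. Its complement is therefore a hypersurface $\{\Delta=0\}$.

As the unique open $K$-orbit, $O$ is also $\mathrm{GL}_2$-invariant. So $\Delta$ is homogeneous, say of degree $N$, and transforms under $K\times\mathrm{GL}_2$ by the characters $N\langle z,\cdot\rangle/\kappa$ and $\det^{N/2}$.

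Since $h=z$, (K2) gives a $K$-semi-invariant $\Phi$ of positive degree that is generically nonzero on $\beta$. The function $\Phi^N/\Delta^{\deg\Phi}$ is $K$-invariant, hence constant. So $\Delta(\beta)$ is a nonzero section of a line bundle of degree $N(\mu-\tau_C/\kappa)=0$. It vanishes nowhere, and $\beta$ lies in $O$ at every point of $C$.

At each point we may thus take $\beta_1,\beta_2$ to be a basis of $\mathfrak s^+$. By (10), equation (3) splits into eight copies of the same equation in $\mathfrak{sl}_3$. In each copy it implies $\beta_1\gamma_2=\beta_2\gamma_1$, where the $\beta_i$ are independent column vectors and the $\gamma_i$ are row vectors. Hence $\gamma=0$.

Finally, let $\mathcal A$ be the kernel of $\operatorname{ad}\beta$ on $P(\mathfrak k)$. Its fibres are conjugate to $\mathfrak a$. The invariant form is nondegenerate on $\mathfrak a$, so $\deg\mathcal A=0$. This proves (M) and completes the proof of Proposition 4. ∎

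## 6. Proof of Theorem 2

**The inequalities.** For reductive $\rho$, inequalities (1) and (2) are Proposition 4.

If $\rho$ is not reductive, its image lies in a proper parabolic subgroup of $G$. Take a minimal such subgroup, and let $\rho_0$ be the projection of $\rho$ to a Levi factor. Then $\rho_0$ is reductive, and $\rho_0=\lim a_t^{-1}\rho\,a_t$ for a nontrivial one-parameter group of transvections $a_t$ centralising $\rho_0$. The class $[f^*\omega_D]$ is a fixed multiple of a Chern class, so it is constant under deformation. Hence $\tau(\rho)=\tau(\rho_0)$, and the inequalities hold for $\rho$.

**Equality for reductive $\rho$.** Suppose $\tau(\rho)=rK_Y^n/(n+1)$, and take $f$ as in (F1). By (M), $\gamma$ vanishes at every point of every good curve. Good curves cover a dense subset of $U$, so $f$ is holomorphic.

Fix a good curve $C$. By (F2), $\mathcal A$ is flat. Since $\pi_1(C)\to\pi_1(U)$ is onto, $\mathcal A$ corresponds to a subspace $\mathfrak a_0\subset\mathfrak g$ invariant under all of $\rho(\pi_1U)$. Let $B\subset D$ be the common zero set of the Killing fields given by the real and imaginary parts of elements of $\mathfrak a_0$.

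Because $\mathcal A\subset P(\mathfrak k)$, the set $B$ contains $f(x)$ for every $x$ lying over $C$. It is a connected, totally geodesic, $\rho$-invariant complex submanifold. The function $\operatorname{dist}(f,B)^2$ descends to $U$. It is plurisubharmonic, hence constant, and it vanishes on $C$. So $f(\widetilde U)\subset B$.

Let $x$ lie over $C$, and take $f(x)$ as base point. By (M), the complexified tangent space of $B$ at $f(x)$ is contained in $k(\mathfrak s^+\oplus\mathfrak s^-)$ for some $k\in K$. Since $df_x$ is injective, the two spaces are equal. In particular $\dim B=n$.

To see that $B$ is a standard ball, note that both $\mathfrak s$ and $k\mathfrak s$ are stable under conjugation with respect to the compact form. The normaliser of $\mathfrak s$ in $K$ acts on $\mathfrak s^+$ through all of $\mathrm{GL}_n$. So we may choose $k$ to be an isometry on $\mathfrak s^+$. Since $k$ preserves the invariant form, its restriction to $\mathfrak s$ then commutes with the compact conjugation. The positive factor in the polar decomposition of $k$ therefore centralises $\mathfrak s$. We may thus take $k$ in the compact isotropy group, and $B$ is standard.

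The Jacobian of $f:\widetilde U\to B$ defines an analytic divisor in $U$ that misses $C$. By the Remmert–Stein theorem, its closure in $Y$ is a divisor. Every nonzero effective divisor on $Y$ meets the ample complete intersection $C$. So the Jacobian vanishes nowhere, and $f$ is a local biholomorphism.

**Uniqueness.** Let $f'$ be another equivariant pluriharmonic map. The function $\operatorname{dist}(f,f')^2$ is plurisubharmonic on $U$, hence constant. Put $\xi=\exp_{f(x)}^{-1}f'(x)$. In the second variation formula for the squared distance all terms are nonnegative, so its curvature term vanishes. In a symmetric space this means $[\xi,df_x(v)]=0$ for every real tangent vector $v$.

So $\xi$ commutes with $T_{f(x)}B$, and hence with the grading element $z_{\mathfrak s}$ of the algebra that this space generates. But $z_{\mathfrak s}$ has no zero eigenvalue on $\mathfrak p^\pm$. Its eigenvalues on $\mathfrak p^+$ lie in $\{1,\frac n{n+1}\}$ in case (a), and equal $1$ in case (b). Thus $\xi=0$ and $f'=f$.

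**Reductivity.** Suppose a non-reductive $\rho$ attains equality in (1). Then so does $\rho_0$. If $f_0$ is the pluriharmonic map for $\rho_0$, the maps $a_t\circ f_0$ are distinct $\rho_0$-equivariant pluriharmonic maps. This contradicts uniqueness.

**Converse.** Let $f$ be an equivariant local biholomorphism to a standard ball $B$. Then $f^*K_B$ descends to $K_U$. Since $\omega_D/4\pi$ restricts on $B$ to $\frac r{n+1}c_1(K_B)$, we get $\tau(\rho)=rK_Y^n/(n+1)$. ∎

## 7. Proof of Theorem 1

The invariant $i_\rho$ is unchanged on passing to a subgroup of finite index. Choose a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index whose parabolic elements are unipotent. Put $U=\Gamma'\backslash\mathbb B^n$, with Kähler form $\omega$.

Let $Y$ be the minimal compactification of $U$, obtained by adding finitely many cusps. We use its standard properties; see [Mok], which covers non-arithmetic lattices.

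* $Y$ is normal and projective, and $K_Y$ is an ample line bundle.
* $Y$ has a toroidal resolution $\overline U$ whose exceptional divisor $Z$ is a disjoint union of abelian varieties, and $K_{\overline U}+Z$ is the pullback of $K_Y$. Hence $Y$ is log canonical.
* In Siegel coordinates $\{\operatorname{Im}w>|\zeta|^2\}$ at a cusp, the form $dw\wedge d\zeta_1\wedge\dots\wedge d\zeta_{n-1}$ generates $K_Y$ near that cusp.

Theorem 2 therefore applies. It remains to compare the two Toledo invariants.

By [BI], the pullback of the bounded Kähler class is represented by a closed $L^2$ two-form $\alpha$ on $U$ with de Rham class $[f^*\omega_D]$, and
$$i_\rho=\int_U\alpha\wedge\omega^{n-1}\Big/\int_U\omega^n .$$
Let $\eta=(n+1)\omega/4\pi$ be the Chern form of $K_U$. We claim that every closed $L^2$ two-form $\alpha$ satisfies
$$m^{n-1}\int_U\alpha\wedge\eta^{n-1}=\int_C\alpha .\tag{11}$$

Let $\sigma\in H^0(Y,mK_Y)$ be one of the general sections defining $C$. Its divisor $H$ is smooth, compact and contained in $U$. Near a cusp,
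$$|\sigma|^2=|g|^2(\operatorname{Im}w-|\zeta|^2)^{m(n+1)},$$
where $g$ is holomorphic and both $g$ and $1/g$ are bounded. The function $\log(\operatorname{Im}w-|\zeta|^2)$ is a Busemann function, so it has bounded gradient. So does $\log|g|$, by Cauchy estimates on unit balls in the horoball. Hence $d\log|\sigma|^2$ is bounded near the cusps.

Pair the Poincaré–Lelong formula $m\eta=[H]-dd^c\log|\sigma|^2$ with $\psi_j\,\alpha\wedge\eta^{n-2}$, where the $\psi_j$ are exhausting cutoff functions with uniformly bounded gradients. Since $U$ has finite volume, $\alpha$ is integrable, and the error terms tend to zero. Thus
$$m\int_U\alpha\wedge\eta^{n-1}=\int_H\alpha\wedge\eta^{n-2}.$$
On the compact manifold $H$, the class $(m\eta)^{n-2}$ is dual to $C$. This proves (11).

Applying (11) to $\alpha$ and to $\eta$ gives
$$i_\rho=\frac{(n+1)\,\tau(\rho|_{\Gamma'})}{K_Y^n}.$$
So maximality is equality in (1). We may assume $i_\rho=r$. Theorem 2 then gives a $\Gamma'$-equivariant holomorphic map $f$ from $\mathbb B^n$ to a standard ball $B$.

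Give $B$ the metric $\omega_B=\omega_D|_B/r$, of holomorphic sectional curvature $-1$. The Schwarz–Pick lemma gives $f^*\omega_B\le\omega$. In particular $f^*\omega_B$ is bounded, so (11) applies to it, and maximality gives
$$\int_U(\omega-f^*\omega_B)\wedge\omega^{n-1}=0 .$$
Hence $f^*\omega_B=\omega$. Since $\mathbb B^n$ is complete and $B$ is simply connected, $f$ is an isometry onto $B$.

For $g\in\Gamma$, the map $\rho(g)^{-1}\circ f\circ g$ is again holomorphic and $\Gamma'$-equivariant. By the uniqueness in Theorem 2, it equals $f$. So $f$ is $\Gamma$-equivariant.

The totally geodesic embedding $f$ is equivariant for a homomorphism $\varphi:\mathrm{SU}(n,1)\to G$, whose image is generated by the transvections along $B$. The element $\chi(g)=\varphi(g)^{-1}\rho(g)$ fixes $B$ pointwise. The pointwise stabiliser of $B$ is compact and commutes with these transvections. Hence $\chi$ is a homomorphism of the required kind. ∎

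## 8. Proof of Theorem 3

This deduction follows the pattern of [KM10] and [CG].

First let $Y$ be as in Theorem 2. Suppose that $\rho$ factors through $\pi_1(Y)$ and that $\tau(\rho)=rK_Y^n/(n+1)$. The map $f$ of Theorem 2 descends to the preimage of $U$ in the universal cover $\widetilde Y$. It is bounded, so by normality and the maximum principle it extends to a holomorphic map $f:\widetilde Y\to B$. The bundle $f^*K_B$ descends to a line bundle on $Y$. This line bundle agrees with $K_Y$ on $U$, hence everywhere.

The points where the fibre of $f$ has positive dimension form an invariant analytic subset of $\widetilde Y$, which descends to $Y$. Suppose it has an irreducible component $S$, of dimension $e\ge1$. Then $f$ has rank less than $e$ along $S$, so $(f^*\omega_B)^e$ vanishes on $S$. This gives $K_Y^e\cdot S=0$, contradicting ampleness.

So $f$ has discrete fibres and is unramified in codimension one. By purity of the branch locus, it is a local isomorphism. Hence $Y$ is smooth. Since $Y$ is compact, $f^*\omega_B$ is complete. Therefore $f$ is a covering of $B$, and so an isomorphism.

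Now let $X$ be smooth of general type. Its canonical model $Y$ exists [BCHM] and has canonical singularities, and $\pi_1(X)\cong\pi_1(Y)$ by [Ta]. Theorem 2 and the argument above prove the first part of Theorem 3.

Finally let $Y$ be klt. By [GKP, Theorem 1.5 and §8.1], there is a finite Galois cover $Y'\to Y$, étale in codimension one, such that every linear representation of $\pi_1(Y'_{\rm reg})$ factors through $\pi_1(Y')$. Passing to $Y'$ multiplies both sides of (1) by the degree of the cover. The argument above then shows that $Y'$ is a smooth compact ball quotient. ∎
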